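\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\af}{\mathfrak a}
\newcommand{\ch}{\overline{\mathfrak a^+}}
\newcommand{\bs}{\backslash}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\InjR}{\operatorname{InjRad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tors}{\mathrm{tors}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Generators of higher rank lattices]{The number of generators of higher rank lattices with large injectivity radius}
\author{Claude}
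\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the fundamental group of a closed locally symmetric manifold $M$ of non-compact type, with large injectivity radius $R$, is generated by $O(\vol(M)/R^{\nu-3})$ elements. Here $\nu$ is the rank plus the number of indivisible restricted roots. This answers a question of Fr\k{a}czyk, Mellick and Wilkens, with an exponent at least six times the one asked for. For $\SL_n(\R)$ it raises the best known exponent from $(n-2)/2$ to $n^2-4$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed Riemannian manifold with fundamental group $\Gamma$, and let $d(\Gamma)$ be the least number of generators of $\Gamma$. If the curvature of $M$ is bounded and its injectivity radius is bounded below, then the nerve of a cover by small balls shows that
\begin{equation}\label{eq:linear}
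d(\Gamma)\ll\vol(M)\qquad\text{and}\qquad \log|H_1(M,\Z)_{\tors}|\ll\vol(M).
\end{equation}
For hyperbolic surfaces the first bound has the correct order, however large the injectivity radius may be. For locally symmetric manifolds of rank at least two, both bounds improve as the injectivity radius grows. This paper concerns the rate of that improvement.

\subsection{The higher rank setting}

Let $X=G/K$ be a symmetric space of non-compact type and of rank $r\ge2$, where $G$ is the identity component of the isometry group. Let $\Gamma\subset G$ be a torsion free cocompact lattice and put $M=\Gamma\bs X$. For $x\in X$, or for its image in $M$, we write
\[
\inj(x)=\tfrac12\min\{\dist(x,\gamma x):1\ne\gamma\in\Gamma\}.
\]
We denote the minimum of this function by $\InjR(M)$, and the subset of $M$ on which it is less than $R$ by $M_{<R}$.

Gelander \cite{Ge} proved the first bound in \eqref{eq:linear} for irreducible lattices with no assumption on the injectivity radius. Ab\'ert, Gelander and Nikolov \cite{AGN} conjectured that in higher rank the number of generators is sublinear in the volume. They proved this, and the analogous statement for torsion, for subgroups of right-angled lattices. Fr\k{a}czyk \cite{Fr} obtained a sublinear bound for the first homology modulo $2$ of general torsion free higher rank lattices. Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} then proved that $d(\Gamma)=o(\vol(M))$ along Benjamini--Schramm convergent sequences. Their proof passes to a limiting object and gives no rate. They asked \cite[Question 6]{FMW} for the quantitative bound
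\begin{equation}\label{eq:question}
d(\Gamma)\ll\frac{\vol(M)}{R^{(r-1)/2}},\qquad R=\InjR(M).
\end{equation}
The strongest result in this direction is due to Slutsky \cite[Theorem 1.2]{Sl}, who proved that
\begin{equation}\label{eq:slutsky}
\max\big\{d(\Gamma),\ \log|H_1(M,\Z)_{\tors}|\big\}\ll\frac{\vol(M)(\log R)^2}{R^{(r-1)/2}}.
\end{equation}
The exponent $(r-1)/2$ is that of the polynomial factor in the volume of a large geodesic ball in $X$.

\subsection{The main result}

Let $q$ be the number of indivisible positive restricted roots of $G$, counted without multiplicity, and put
\[
\nu=r+2q.
\]
When $G$ is split, $\nu=\dim G$.

\begin{theorem}\label{thm:main}
Let $X$ be a symmetric space of non-compact type and rank at least $2$. There are constants $C,R_0>0$, depending only on $X$, with the following property. If $\Gamma\subset G$ is a torsion free cocompact lattice and $M=\Gamma\bs X$ has injectivity radius $R\ge R_0$, then
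\[
d(\Gamma)\le C\,\frac{\vol(M)}{R^{\nu-3}}
\qquad\text{and}\qquad
\log|H_1(M,\Z)_{\tors}|\le C\,\frac{\vol(M)\log\log R}{R^{\nu-3}}.
\]
\end{theorem}

Since $q\ge r$, we have $\nu-3\ge3(r-1)$. Theorem \ref{thm:main} therefore proves \eqref{eq:question}, and improves the exponent in \eqref{eq:slutsky}, for every $X$. For simple groups the new exponent is quadratic in the rank. Here are some examples.
\[
\begin{array}{c|ccccc}
G\ \text{(up to isogeny)}&\SL_2(\R)^2&\SL_3(\R)&\SL_n(\R)&\mathrm{Sp}_{2n}(\R)&\text{split }E_8\\ \hline
(r-1)/2&1/2&1/2&(n-2)/2&(n-1)/2&7/2\\
\nu-3&3&5&n^2-4&2n^2+n-3&245
\end{array}
\]

Theorem \ref{thm:main} is the case $\varepsilon=1$, $M_{<R}=\emptyset$ of the following statement, which allows a thin part.

\begin{theorem}\label{thm:thin}
Let $X$ be as above and let $\varepsilon>0$. There are constants $C,c,R_0>0$, depending only on $X$ and $\varepsilon$, with the following property. Let $\Gamma\subset G$ be a torsion free cocompact lattice such that $M=\Gamma\bs X$ has $\InjR(M)\ge\varepsilon$. For $R\ge R_0$ put
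\begin{equation}\label{eq:N}
N(R)=R^{3-\nu}\vol(M)+R^{c}\vol(M_{<R}).
\end{equation}
Then $d(\Gamma)\le CN(R)$ and $\log|H_1(M,\Z)_{\tors}|\le CN(R)\log\log R$.
\end{theorem}

\begin{corollary}\label{cor:congruence}
Let $\Gamma_0\subset G$ be a torsion free, cocompact, irreducible arithmetic lattice. Every congruence subgroup $\Gamma\subset\Gamma_0$ of sufficiently large covolume $v$ satisfies
\[
d(\Gamma)\ll_{\Gamma_0}\frac{v}{(\log v)^{\nu-3}}
\qquad\text{and}\qquad
\log|H_1(\Gamma,\Z)_{\tors}|\ll_{\Gamma_0}\frac{v\log\log\log v}{(\log v)^{\nu-3}}.
\]
\end{corollary}

\begin{remark}
In the setting of Theorem \ref{thm:main}, the proof produces a connected graph which maps to $M$, is surjective on fundamental groups, and has geodesic edges of total length $O(R^{4-\nu}\vol(M))$. This one graph carries $H_1(M,A)$ for every abelian group $A$. Short representatives for $A=\Z/2\Z$ were the main tool of \cite{Fr}.
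\end{remark}

\begin{remark}
We do not claim that these bounds give the true order of $d(\Gamma)$, which is expected to be much smaller. For non-uniform lattices in higher rank simple groups, Lubotzky and Slutsky \cite{LS} obtain a bound logarithmic in the covolume by arithmetic methods. Theorem \ref{thm:main} uses no arithmetic. We discuss the limits of the method in \S\ref{sec:remarks}.
\end{remark}

\subsection{Comments on the proof}

As in \cite{FMW} and \cite{Sl}, we build a sparse connected $\Gamma$-invariant graph on a Poisson process of very low intensity. From \cite{Sl} we also take the use of a fixed fine net to repair the rare places where the process fails, and the use of Gabber's lemma to control torsion. In \cite{Sl} the graph is the $1$-skeleton of the nerve of a cover of $M$ by large balls. Our argument differs in two ways.

\begin{itemize}
\item The edges that we keep are mostly too short to come from a cover. We discard an edge $xy$ whenever some point $z$ of the process is closer to both $x$ and $y$ than they are to each other. This rule does not affect connectivity; it is a variant of the one defining Toussaint's relative neighbourhood graph \cite{To}. The number of surviving edges is then governed by the volume of an intersection of two balls. That connectivity in higher rank can survive well below the covering intensity was shown qualitatively, for Voronoi percolation, by Greb\'ik and Recke \cite{GR}.

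\item We use balls whose radial part is a simplex with one face on a level set of $\rho$, and we prove that two such balls have a large intersection (Theorem \ref{thm:geom}). The exponent $\nu-3$ comes from this estimate. The proof counts triangles on average, using the Harish-Chandra $\Xi$-function, and then moves their vertices outwards to reach any prescribed side lengths.
\end{itemize}

Sets with polytopal radial part, and the intersections of their translates, were used by Brumley and Matz \cite{BM} in the study of eigenfunctions. Upper bounds for intersections of spherical shells are proved in \cite{BMMP}. That paper also records an example of Peterson for $\mathrm{PGL}_3(\mathbb Q_p)$ in which the intersection volume has an extra polynomial factor, and Theorem \ref{thm:geom} is a lower bound of this kind. Ideal Poisson--Voronoi tessellations for Finsler metrics are studied in \cite{DRW}.

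\section{Outline of proof and reduction steps}\label{sec:outline}

We state two intermediate results, one geometric and one probabilistic, and deduce Theorem \ref{thm:thin} and Corollary \ref{cor:congruence} from them. Implied constants depend only on $X$ and, when a lattice is involved, on $\varepsilon$.

\subsection{The polytopal balls}\label{sec:balls}

Let $o\in X$ be the point fixed by $K$ and let $G=K\exp(\ch)K$ be a Cartan decomposition. We write $\Sigma^+$ for the positive restricted roots, $m_\alpha$ for their multiplicities, $\Delta$ for the simple roots, and $\rho=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\alpha$. Let $\kappa:G\to\ch$ be the Cartan projection. For $x=go$ and $y=ho$ put
\[
\delta(x,y)=\kappa(g^{-1}h)\in\ch,\qquad \ell(x,y)=\rho(\delta(x,y)).
\]
We give $\af$ the Euclidean norm for which $\|\delta(x,y)\|=\dist(x,y)$. The function $\ell$ is a $G$-invariant metric on $X$, and $\ell\asymp\dist$; see Appendix \ref{app}.

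For $L\ge0$ we call a pair $x,y$ \emph{$L$-regular} if $\alpha(\delta(x,y))\ge L$ for all $\alpha\in\Delta$. This condition is symmetric in $x$ and $y$, and every pair is $0$-regular. Our balls are the sets
\[
E_{L,s}(x)=\{z\in X:\ \text{the pair $x,z$ is $L$-regular and }\ell(x,z)\le s\}.
\]

\subsection{The net}\label{sec:net}

Let $\Gamma$ be as in Theorem \ref{thm:thin} and put $\varepsilon_0=\min\{1,\varepsilon\}/4$. Let $\cN\subset X$ be the preimage of a maximal $\varepsilon_0$-separated subset of $M$. The open balls of radius $\varepsilon_0$ about the points of $\cN$ cover $X$. Let $S$ be the nerve of this cover.

Balls in $X$ are convex, so $S$ is contractible by the nerve lemma. Since $\Gamma$ is torsion free and acts freely on $\cN$, it acts freely on $S$. A comparison of volumes shows that $\cN$ has $O(\vol(M))$ orbits and that each vertex of $S$ has degree $O(1)$. Adjacent vertices of $S$ are at distance less than $1$.

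\subsection{The two main estimates}

The first estimate is proved in Section \ref{sec:geom}.

\begin{theorem}[Geometric estimate]\label{thm:geom}
There is $\beta\ge1$, depending only on $X$, such that the following holds. Let $L\ge1$ and $0\le L'\le L$. If the pair $x,y$ is $L'$-regular and $s\ge\frac12\ell(x,y)+\beta L$, then
\[
\vol\big(E_{L,s}(x)\cap E_{L,s}(y)\big)\gg(1+L')^{r+q-2}\,e^{2s-\ell(x,y)}.
\]
\end{theorem}

In Section \ref{sec:prob} we use it to prove the second. By a \emph{$\Gamma$-graph in $X$} we mean a $\Gamma$-invariant set of points of $X$, together with a $\Gamma$-invariant set of unordered pairs of distinct points of that set.

\begin{theorem}[Probabilistic estimate]\label{thm:prob}
There are $c,R_0>0$ such that the following holds for every $\Gamma$ as in Theorem \ref{thm:thin} and every $R\ge R_0$, with $N(R)$ given by \eqref{eq:N}. There exist a $\Gamma$-graph $Y$ in $X$ and an equivariant map $p$ from $\cN$ to the vertices of $Y$ such that:
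\begin{enumerate}
\item $Y$ has $O(N(R))$ orbits of edges, and adjacent vertices are at distance at most $R$;
\item if $v,w$ are adjacent in $S$, then $p(v)$ and $p(w)$ are joined in $Y$ by a path with $O((\log R)^2)$ edges.
\end{enumerate}
\end{theorem}

\subsection{Reduction to the two estimates}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
Take $Y$ and $p$ from Theorem \ref{thm:prob}. Choose a path as in (2) for one edge in each orbit of edges of $S$. This extends $p$ to an equivariant map from the $1$-skeleton $S^{(1)}$ to $Y$. The image is connected and $\Gamma$-invariant, so we may replace $Y$ by the component containing it. Let $n\ll N(R)$ be the number of edges of $\Gamma\bs Y$.

As $\Gamma$ is torsion free, it acts freely on the connected graph $Y$. Hence $\pi_1(\Gamma\bs Y)$ surjects onto $\Gamma$, and $d(\Gamma)\le n$.

For the torsion, attach a disc to $Y$ along $p(\partial\sigma)$ for each triangle $\sigma$ of $S$. We obtain a $2$-complex $Y'$ with a free action of $\Gamma$, and $p$ extends to an equivariant map $S^{(2)}\to Y'$. Since $X$ is contractible, there is also an equivariant map $Y'\to X$, which we may take to be geodesic on edges. The composite $S^{(2)}\to X$ is an equivariant map between simply connected spaces. Therefore
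\[
\Gamma\bs S^{(2)}\longrightarrow\Gamma\bs Y'\longrightarrow M
\]
induces an isomorphism on fundamental groups. It follows that $H_1(M,\Z)$ is a direct summand of $H_1(\Gamma\bs Y',\Z)$.

We finish with Gabber's argument \cite{So}. The torsion subgroup of $H_1(\Gamma\bs Y',\Z)$ is that of the cokernel of the cellular boundary matrix $\partial_2$. Its order is the greatest common divisor of the $k\times k$ minors of $\partial_2$, where $k\le n$ is the rank. By (2), each column of $\partial_2$ has norm $O((\log R)^2)$. Hadamard's inequality now gives $\log|H_1(M,\Z)_{\tors}|\ll n\log\log R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:congruence}]
By \cite[Theorem 1.12]{AB} there are $c',\eta>0$, depending only on $\Gamma_0$, such that
\[
\vol\big((\Gamma\bs X)_{<R}\big)\le e^{c'R}v^{1-\eta}
\]
for every congruence subgroup $\Gamma\subset\Gamma_0$ of covolume $v$ and every $R>1$. Apply Theorem \ref{thm:thin} with $\varepsilon=\InjR(\Gamma_0\bs X)$ and $R=(\eta/2c')\log v$.
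\end{proof}

\subsection{Remarks on the exponent}\label{sec:remarks}

The following remarks are not used in the proofs.

\medskip

\noindent(i) The exponent arises as follows. Take $s$ to be a large multiple of $L$. By Theorem \ref{thm:geom}, a regular pair at $\ell$-distance $s$ has a set of common neighbours of volume $\gg L^{r+q-2}e^{s}$. A Poisson process of intensity $\lambda=L^{2-r-q}e^{-s}$ begins to meet such sets, so that most longer edges can be discarded. The number of shorter edges per unit volume is about $\lambda^2L^{r-1}e^{2s}=L^{3-\nu}$.

\medskip

\noindent(ii) In rank one we have $\nu=3$ and the argument gives no saving. This agrees with the example of hyperbolic surfaces.

\medskip

\noindent(iii) Graphs defined by a distance condition on a Poisson process appear to leave little room for improvement. Take a process of intensity $\lambda$ on $X$, and join two points when they satisfy a given symmetric $G$-invariant condition which forces their distance to be at most $R$. Let $\Omega$ be the set of possible neighbours of $o$. The corresponding integral operator on $L^2(X)$ has norm $\int_\Omega\Xi(o,y)\,dy$, by Herz's principle. By \eqref{eq:ball} and \eqref{eq:anker} below, this norm is
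\[
\ll R^q\sum_{k\ge0}e^{-k}\min\{\vol(\Omega),R^{r-1}e^{2k}\}\ll R^{(\nu-1)/2}\vol(\Omega)^{1/2}.
\]
Suppose that the edge density $\frac12\lambda^2\vol(\Omega)$ is less than a small multiple of $R^{1-\nu}$. Then $\lambda$ times the norm is less than $1$. The expected number of paths from $o$ to $y$ is therefore square integrable in $y$, and connection probabilities are not bounded away from zero. This suggests that such graphs cannot give an exponent beyond $\nu-1$.

\section{Geometric side}\label{sec:geom}

In this section we prove Theorem \ref{thm:geom}. No lattice is involved.

\subsection{Notation and standard estimates}

Let $\iota$ be the opposition involution of $\af$. It is a linear isometry which preserves $\ch$ and $\rho$ and permutes $\Delta$, and $\delta(y,x)=\iota\delta(x,y)$. Let $H_0\in\af$ be defined by $\alpha(H_0)=1$ for all $\alpha\in\Delta$, so that $\iota H_0=H_0$. We have
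\begin{equation}\label{eq:lip}
\|\delta(x,y)-\delta(x',y')\|\le\dist(x,x')+\dist(y,y');
\end{equation}
see \cite[Lemma 2.3]{Ka}. In the other direction, for any $x,y,y'\in X$,
\begin{equation}\label{eq:rotate}
\text{there is $g\in G$ with $gx=x$ and }\dist(gy,y')=\|\delta(x,y)-\delta(x,y')\|.
\end{equation}
Indeed, if $x=o$, $y=ke^Ho$ and $y'=k'e^{H'}o$ with $H,H'\in\ch$, then $g=k'k^{-1}$ has this property.

The volume density in polar coordinates is a constant multiple of $\prod_{\alpha\in\Sigma^+}(\sinh\alpha(H))^{m_\alpha}$; see \cite[Ch.~I, \S5]{He}. It is $\ll e^{2\rho(H)}$ on $\ch$, and $\gg e^{2\rho(H)}$ outside any fixed neighbourhood of the walls. Hence, for $a\ge1$,
\begin{equation}\label{eq:shell}
\vol\{y:\|\delta(x,y)-H\|\le a\}\asymp_a e^{2\rho(H)}\qquad(H\in\ch),
\end{equation}
and the upper bound holds for all $H\in\af$. For the same reason,
\begin{equation}\label{eq:ball}
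e^{2t}\ll\vol\{y:\ell(x,y)\le t\}\ll t^{r-1}e^{2t}\qquad(t\ge1).
\end{equation}

Let $\Xi$ be the spherical function of $G$ with parameter $0$, and write $\Xi(go,ho)=\Xi(g^{-1}h)$. This kernel is symmetric. The product formula for spherical functions \cite[Ch.~IV, \S2]{He} reads
\begin{equation}\label{eq:product}
\int_K\Xi(x,ky)\,dk=\Xi(o,x)\,\Xi(o,y),
\end{equation}
where $dk$ is the probability Haar measure. Let $\Sigma_0^+$ be the set of the $q$ indivisible positive roots. Anker \cite{An} proved that
\begin{equation}\label{eq:anker}
\Xi(e^H)\asymp e^{-\rho(H)}\prod_{\alpha\in\Sigma_0^+}(1+\alpha(H))\qquad(H\in\ch).
\end{equation}

Finally, $\delta$ is almost additive along a generic broken geodesic. The following well-known lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:generic}
There is $C_0>0$ such that the following holds for all $x_1,y\in X$ and $U\in\ch$. Choose $x$ at random in $\{x:\delta(x,x_1)=U\}$, according to the probability measure invariant under the stabilizer of $x_1$. Then, with probability at least $3/4$,
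\[
\|\delta(x,y)-U-\delta(x_1,y)\|\le C_0.
\]
\end{lemma}

\subsection{Counting triangles on average}

The \emph{sides} of a triangle $(x_1,x_2,x_3)\in X^3$ are
\[
\sigma(x_1,x_2,x_3)=\big(\delta(x_1,x_2),\,\delta(x_2,x_3),\,\delta(x_3,x_1)\big)\in\af^3.
\]
For a compact set $Z\subset\af^3$ put
\[
\tau(Z)=\int_X\int_X\mathbf 1_Z\big(\sigma(o,x_2,x_3)\big)\,dx_2\,dx_3.
\]
Since $G$ is unimodular, $\int_XF(o,y)\,dy=\int_XF(y,o)\,dy$ for every $G$-invariant Borel function $F\ge0$ on $X^2$. So we may compute $\tau(Z)$ by fixing any one of the three vertices and integrating over the other two. In particular, $\tau$ is invariant under cyclic permutation of the coordinates of $\af^3$.

\begin{lemma}\label{lem:core}
For each $m\ge1$ there are $A\in\ch$ with $\|A\|\le2m$, and $t_2,t_3\in[0,\|\rho\|m]$, such that the compact set
\[
Z=\big\{(A_1,A_2,A_3)\in(\ch)^3:\ \|A_1-A\|\le1,\ |\rho(A_2)-t_2|\le1,\ |\rho(A_3)-t_3|\le1\big\}
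\]
satisfies $\tau(Z)\gg m^{r+q-2}e^{\rho(A)+t_2+t_3}$.
\end{lemma}

\begin{proof}
Let $B$ be the geodesic ball of radius $m$ about $o$, and consider
\[
I=\int_B\int_Be^{-\ell(x_1,x_2)-\ell(x_2,o)-\ell(o,x_1)}\,dx_1\,dx_2.
\]
Here $\dist(x_1,x_2)\le2m$, so the upper bound in \eqref{eq:anker} gives $e^{-\ell(x_1,x_2)}\gg m^{-q}\,\Xi(x_1,x_2)$. Insert this, replace $x_2$ by $kx_2$, and average over $k\in K$. By \eqref{eq:product},
\[
I\gg m^{-q}\Big(\int_B\Xi(o,x)e^{-\ell(o,x)}\,dx\Big)^2.
\]
Fix a closed ball $D_0$ of positive radius, contained both in the open chamber and in the unit ball of $\af$. On $mD_0$ the polar density is $\gg e^{2\rho(H)}$, and $\Xi(e^H)\gg m^qe^{-\rho(H)}$ by \eqref{eq:anker}. The last integral is therefore $\gg m^{r+q}$, and
\[
I\gg m^{2r+q}.
\]

As $x_1$ and $x_2$ range over $B$, the vector $(\delta(x_1,x_2),\ell(x_2,o),\ell(o,x_1))$ ranges over a subset of $\af\times\R^2$ of diameter $O(m)$. Cover this subset by $O(m^{r+2})$ unit balls centred at its own points. One of them, with centre $(A,t_2,t_3)$ say, contributes $\gg m^{r+q-2}$ to $I$. The triangles $(x_1,x_2,o)$ making up this contribution have sides in $Z$, and on them the integrand is $\ll e^{-\rho(A)-t_2-t_3}$. The lemma follows.
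\end{proof}

\subsection{Moving the vertices}

Lemma \ref{lem:core} gives no control over $(A,t_2,t_3)$ beyond its size. We now show that the sides can be lengthened without losing the polynomial factor. The next lemma will bound the resulting overcount.

\begin{lemma}\label{lem:between}
Let $a\ge1$ and $x,y\in X$, and let $U,V\in\af$ satisfy $U+V=\delta(x,y)$. Then the set
\[
F=\{z\in X:\|\delta(x,z)-U\|\le a,\ \|\delta(z,y)-V\|\le a\}
\]
has volume $O_a(1)$.
\end{lemma}

\begin{proof}
Put $H=\delta(x,y)$, and consider the set of pairs $(z,y')$ with
\[
\|\delta(x,z)-U\|\le a,\qquad\|\delta(z,y')-V\|\le a+1.
\]
By \eqref{eq:shell} it has measure $\ll_ae^{2\rho(U)}e^{2\rho(V)}=e^{2\rho(H)}$.

Now let $y'$ satisfy $\|\delta(x,y')-H\|\le1$. By \eqref{eq:rotate} there is $g$ fixing $x$ with $\dist(gy,y')\le1$. By \eqref{eq:lip}, the pair $(z,y')$ lies in the set above for every $z\in gF$. Such $y'$ fill a volume $\gg e^{2\rho(H)}$, so the set has measure $\gg e^{2\rho(H)}\vol(F)$. Comparing the two bounds proves the lemma.
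\end{proof}

For a compact set $Z\subset\af^3$, let $Z^{[a]}$ denote its closed $a$-neighbourhood with respect to the maximum of the norms of the three coordinates. Put $C_1=C_0+1$.

\begin{lemma}\label{lem:legs}
Let $Z\subset\af^3$ be compact and let $U,V,W\in\ch$. Then
\[
\tau\Big(\big(Z+(U+\iota V,\ V+\iota W,\ W+\iota U)\big)^{[3C_1]}\Big)\gg e^{2\rho(U+V+W)}\,\tau(Z).
\]
\end{lemma}

\begin{proof}
Put $Z_1=(Z+(U,0,\iota U))^{[C_1]}$. It is enough to prove that
\begin{equation}\label{eq:oneleg}
\tau(Z_1)\gg e^{2\rho(U)}\tau(Z),
\end{equation}
since by cyclic symmetry we can then apply the same inequality at the second vertex with $V$ and at the third with $W$.

Fix $x_2=o$. Let $Q$ be the set of $(x,x_1,x_3)\in X^3$ such that $\sigma(x_1,x_2,x_3)\in Z$ and
\[
\|\delta(x,x_1)-U\|\le1,\qquad\|\delta(x,x_i)-U-\delta(x_1,x_i)\|\le C_1\quad(i=2,3).
\]
We estimate the measure of $Q$ in two ways.

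First fix $x_1,x_3$ with $\sigma(x_1,x_2,x_3)\in Z$. For each $U'\in\ch$ with $\|U'-U\|\le1$, apply Lemma \ref{lem:generic} to the set $\{x:\delta(x,x_1)=U'\}$, once with $y=x_2$ and once with $y=x_3$. At least half of this set satisfies $(x,x_1,x_3)\in Q$. By \eqref{eq:shell}, the measure of $Q$ is $\gg e^{2\rho(U)}\tau(Z)$.

Next fix $x$ and $x_3$. If $(x,x_1,x_3)\in Q$ for some $x_1$, then $\sigma(x,x_2,x_3)\in Z_1$; for the third side we use $\delta(x_3,x)=\iota\delta(x,x_3)$. The set of such $x_1$ has volume $O(1)$, by Lemma \ref{lem:between} applied to the pair $x,x_2$ with $a=C_1$. So the measure of $Q$ is $\ll\tau(Z_1)$. This proves \eqref{eq:oneleg}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:geom}}

We first fix some constants depending only on $X$. Let $\mu$ be the largest of the norms of $\rho$ and of the simple roots, and put
\[
b=\max\{1,\ 4\mu,\ 2\mu/\rho(H_0)\},\qquad C_2=1+3C_1+b\|H_0\|,\qquad C_3=1+\mu(3C_1+C_2).
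\]
Let $H=\delta(x,y)$ and $m=1+L'/b$, so that $m\le2L$ and $m\asymp1+L'$. Let $A,t_2,t_3$ and $Z$ be given by Lemma \ref{lem:core} for this $m$.

\medskip

\noindent\emph{Choice of $U$, $V$ and $W$.} Put $D=H+bH_0-A$. For $\alpha\in\Delta$ we have
\[
\alpha(D)\ge L'+b-2\mu m\ge bm/2.
\]
Thus $D\in\ch$ and $\rho(D)\ge\frac12bm\,\rho(H_0)\ge\mu m\ge|t_2-t_3|$. We can therefore choose $\theta\in[0,1]$ such that the vectors $U=\theta D$ and $V=(1-\theta)\iota D$ satisfy
\[
t_2+\rho(V)=t_3+\rho(U)=u,\qquad\text{where } u=\tfrac12\big(t_2+t_3+\rho(D)\big).
\]
Note that $U+\iota V=D$, and that
\[
u\le\tfrac12\rho(H)+2\mu L+\tfrac12b\,\rho(H_0).
\]
Define $W=wH_0$ by the condition $\rho(W)=s-u-C_3$. Since $s\ge\frac12\rho(H)+\beta L$ and $L\ge1$, we have
\[
w\ge L+C_3,
\]
provided that $\beta$ is large enough in terms of $X$. This fixes $\beta$.

\medskip

\noindent\emph{Counting triangles.} Let $Z'=\big(Z+(D,\ V+W,\ W+\iota U)\big)^{[3C_1]}$. Lemmas \ref{lem:core} and \ref{lem:legs} give
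\[
\tau(Z')\gg m^{r+q-2}\exp\big(2\rho(D)+2\rho(W)+\rho(A)+t_2+t_3\big).
\]
The exponent equals $\rho(A+D)+2u+2\rho(W)=\rho(H)+2s+O(1)$. Hence
\begin{equation}\label{eq:many}
\tau(Z')\gg m^{r+q-2}e^{\rho(H)+2s}.
\end{equation}

\medskip

\noindent\emph{Passing to the given pair.} Compute $\tau(Z')$ by fixing the first vertex at $x$. If $\sigma(x,y',z)\in Z'$, then $\|\delta(x,y')-H\|\le C_2$, because $A+D=H+bH_0$. By \eqref{eq:shell}, these $y'$ lie in a set of volume $O(e^{2\rho(H)})$. So \eqref{eq:many} provides one such $y'$ for which
\[
F=\{z:\sigma(x,y',z)\in Z'\}\qquad\text{satisfies}\qquad\vol(F)\gg m^{r+q-2}e^{2s-\rho(H)}.
\]
By \eqref{eq:rotate} there is $g\in G$ with $gx=x$ and $\dist(gy',y)\le C_2$. It remains to check that $gF\subset E_{L,s}(x)\cap E_{L,s}(y)$.

Let $z\in F$. By \eqref{eq:lip} there is $(A_1,A_2,A_3)\in Z$ such that $\delta(y,gz)$ and $\delta(gz,x)$ lie within $3C_1+C_2$ of
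\[
A_2+V+W\qquad\text{and}\qquad A_3+W+\iota U,
\]
respectively. On each of these two vectors, every simple root is at least $w\ge L+C_3$, and $\rho$ is at most $u+1+\rho(W)=s+1-C_3$. By the choice of $C_3$, the pairs $y,gz$ and $gz,x$ are $L$-regular and have $\ell$-distance at most $s$. \qed

\section{Probabilistic side}\label{sec:prob}

In this section we prove Theorem \ref{thm:prob}. Throughout, $R$ is large in terms of $X$.

\subsection{Parameters}

Let $\beta$ be as in Theorem \ref{thm:geom}, and put
\[
L=c_0R,\qquad T=2\beta L,\qquad\lambda=L^{2-r-q}e^{-T}.
\]
Since $\ell\asymp\dist$, we may choose $c_0>0$, depending only on $X$, so small that
\begin{equation}\label{eq:local}
\ell(x,y)\le2T\quad\Longrightarrow\quad\dist(x,y)<R/4.
\end{equation}
Put $h_j=(3/2)^j$ for $j\ge0$. Let $J$ be the least integer with $h_J\ge4(r+q)\log L$. For large $R$ we have
\begin{equation}\label{eq:J}
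h_J+\|\rho\|\le h_{J+1}\le9(r+q)\log L\le T,\qquad 2^{J}\le h_J^2\ll(\log R)^2.
\end{equation}

Take a Poisson process of intensity $\lambda$ on $M\smallsetminus M_{<R/4}$, and let $\cP$ be its preimage in $X$. We call $x\in X$ \emph{deep} if $\inj(x)\ge R/2$. The function $\inj$ is $1$-Lipschitz. So if $x$ is deep, the open ball $B(x,R/4)$ embeds in $M\smallsetminus M_{<R/4}$, and
\begin{equation}\label{eq:void}
\mathbb P(\cP\cap F=\emptyset)=e^{-\lambda\vol(F)}\qquad\text{for every Borel set }F\subset B(x,R/4).
\end{equation}

\subsection{The graph}

Consider a pair $x,y$ of distinct points of $\cP$. For $0\le j\le J$, we say that it has \emph{level $j$} if it is $L$-regular and $\ell(x,y)\le T+h_j$. We say that it has \emph{level $J+1$} if $\ell(x,y)\le T+h_{J+1}$, with no regularity condition. A pair of a given level also has all higher levels.

For $0\le j\le J$, a pair $x,y$ of level $j+1$ is called \emph{$j$-essential} if
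\[
\cP\cap E_{L,T+h_j}(x)\cap E_{L,T+h_j}(y)=\emptyset.
\]
Let $Y_0$ be the $\Gamma$-graph with vertex set $\cP$ whose edges are the pairs of level $0$ and the pairs which are $j$-essential for some $j$.

\begin{lemma}\label{lem:paths}
For $0\le j\le J+1$, any pair of level $j$ is joined in $Y_0$ by a path with at most $2^j$ edges.
\end{lemma}

\begin{proof}
This is clear for $j=0$. Let $x,y$ have level $j+1$. If the pair is $j$-essential, it is an edge. Otherwise there is $z\in\cP$ such that $x,z$ and $z,y$ both have level $j$; note that $z\ne x,y$, since these two pairs are $L$-regular. The lemma follows by induction.
\end{proof}

\subsection{Counting edges}

\begin{lemma}\label{lem:edges}
The expected number of orbits of edges of $Y_0$ is
\[
\ll R^{3-\nu}\vol(M)+R^{18(r+q)}\vol(M_{<R}).
\]
\end{lemma}

\begin{proof}
We count orbits of ordered pairs $(x,y)$. By \eqref{eq:local} and \eqref{eq:J}, every pair that has a level satisfies $\dist(x,y)<R/4$. The ball $B(x,R/4)$ embeds in $M$ for every $x\in\cP$. So these orbits correspond injectively to ordered pairs of distinct points of the Poisson process on $M$.

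We use the Mecke formula \cite[Theorem 4.4]{LP}. It states that the expected number of ordered pairs of distinct points of the process having a given property is $\lambda^2$ times the integral, over $x$ and $y$, of the probability that the property holds after $x$ and $y$ have been added to the process. By \eqref{eq:ball}, the pairs of level $j$ with $x$ above a Borel set $M'\subset M$ thus have an expected number of orbits at most
\begin{equation}\label{eq:pairs}
\lambda^2\vol(M')\vol\{y:\ell(o,y)\le T+h_j\}\ll\lambda^2L^{r-1}e^{2T+2h_j}\vol(M')=L^{3-\nu}e^{2h_j}\vol(M').
\end{equation}
Taking $j=0$ and $M'=M$ deals with the pairs of level $0$. Taking $j=J+1$ and $M'=M_{<R}$, and using \eqref{eq:J}, deals with all pairs for which $x$ is not deep.

It remains to count $j$-essential pairs with $x$ deep. Suppose that $x,y$ satisfy the conditions defining level $j+1$, and put $F=E_{L,T+h_j}(x)\cap E_{L,T+h_j}(y)$. Theorem \ref{thm:geom} applies with $s=T+h_j$, since
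\[
\tfrac12\ell(x,y)+\beta L\le T+\tfrac34h_j.
\]
Moreover $2s-\ell(x,y)\ge T+h_j/2$. If $j<J$, the pair is $L$-regular. We take $L'=L$ and obtain
\[
\lambda\vol(F)\gg\lambda L^{r+q-2}e^{T+h_j/2}=e^{h_j/2}.
\]
If $j=J$, we take $L'=0$. The definition of $J$ gives
\[
\lambda\vol(F)\gg L^{2-r-q}e^{h_J/2}\ge e^{h_J/4}.
\]
In both cases $F\subset B(x,R/4)$. By \eqref{eq:void}, the probability that $\cP$ misses $F$ is at most $\exp(-c_1e^{h_j/4})$, where $c_1>0$ depends only on $X$. Adding points to the process cannot increase this probability. Inserting it in the integral that gave \eqref{eq:pairs}, at level $j+1$, we find that the remaining pairs contribute
\[
\ll L^{3-\nu}\vol(M)\sum_{j\ge0}e^{3h_j}\exp(-c_1e^{h_j/4})\ll L^{3-\nu}\vol(M).
\]
Since $L\asymp R$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:prob}}

Take $c=18(r+q)$. Call a point $v\in\cN$ \emph{served} if there is $x\in\cP$ with $\ell(v,x)\le(T+h_J)/2$. If $v$ is deep, then by \eqref{eq:ball} and \eqref{eq:void} the probability that it is not served is at most
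\[
\exp(-c_2\lambda e^{T+h_J})\le e^{-c_2L},
\]
for some $c_2>0$ depending only on $X$. The points of $\cN$ which are not deep form $O(\vol(M_{<R}))$ orbits, because the balls of radius $\varepsilon_0/2$ about their images in $M$ are embedded, disjoint, and contained in $M_{<R}$. The expected number of orbits of unserved points is therefore
\[
\ll e^{-c_2L}\vol(M)+\vol(M_{<R})\ll N(R).
\]
By this and Lemma \ref{lem:edges}, we can fix a realization of $\cP$ for which the orbits of edges of $Y_0$ and the orbits of unserved points together number $O(N(R))$.

For served $v$, let $p(v)$ be a point $x\in\cP$ as in the definition. For unserved $v$, let $p(v)=v$. The choices can be made equivariantly, since $\Gamma$ acts freely on $\cN$. We form $Y$ from $Y_0$ by adding the unserved points as vertices, and by adding the edge $\{p(v),p(w)\}$ whenever $v,w$ are adjacent in $S$, at least one of them is unserved, and $p(v)\ne p(w)$. As $S$ has bounded degree, this adds $O(N(R))$ orbits of edges. The endpoints of every edge of $Y$ are at $\ell$-distance at most $2T$. Together with \eqref{eq:local}, this proves (1).

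For (2), let $v,w$ be adjacent in $S$. If one of them is unserved, then $p(v)$ and $p(w)$ are equal or adjacent. If both are served, the triangle inequality and \eqref{eq:J} give
\[
\ell(p(v),p(w))\le T+h_J+\|\rho\|\le T+h_{J+1}.
\]
So $p(v)$ and $p(w)$ are equal or form a pair of level $J+1$. By Lemma \ref{lem:paths} and \eqref{eq:J}, they are joined by a path with at most $2^{J+1}\ll(\log R)^2$ edges. \qed

\appendix

\section{The Cartan projection of a product}\label{app}

We prove here the two facts about $\kappa$ that were left open above. The group $G$ is the identity component of the real points of an adjoint semisimple group. For each $\alpha\in\Delta$ it has a finite-dimensional irreducible real representation $\pi_\alpha$ whose highest restricted weight $\chi_\alpha$ is a positive multiple of the fundamental weight attached to $\alpha$. The representation space has an inner product for which $K$ acts orthogonally and $\exp\af$ acts by symmetric operators; see \cite[Chapter 6]{BQ}. For the corresponding operator norm,
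\begin{equation}\label{eq:norm}
\log\|\pi_\alpha(g)\|=\chi_\alpha(\kappa(g))\qquad(g\in G).
\end{equation}

\subsection{The metric $\ell$}

By \eqref{eq:norm}, each function $\chi_\alpha\circ\kappa$ is subadditive on $G$. Since $\rho$ is a combination of the $\chi_\alpha$ with non-negative coefficients, $\ell$ satisfies the triangle inequality. It is symmetric because $\rho\circ\iota=\rho$. Finally $\ell\asymp\dist$, because $\rho$ is positive on $\ch\smallsetminus\{0\}$.

\subsection{Proof of Lemma \ref{lem:generic}}

We may assume that $x_1=o$ and $y=e^Ho$ with $H\in\ch$. Then $x=k^{-1}e^{-U}o$ with $k$ Haar distributed in $K$, and $\delta(x,y)=\kappa(e^Uke^H)$.

Let $v_\alpha$ be a unit vector of weight $\chi_\alpha$, and put $f_\alpha(k)=\langle\pi_\alpha(k)v_\alpha,v_\alpha\rangle$. Then
\[
e^{\chi_\alpha(U+H)}|f_\alpha(k)|=|\langle\pi_\alpha(e^Uke^H)v_\alpha,v_\alpha\rangle|\le\|\pi_\alpha(e^Uke^H)\|\le e^{\chi_\alpha(U+H)}.
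\]
By \eqref{eq:norm}, it follows that
\[
\big|\chi_\alpha\big(\kappa(e^Uke^H)-U-H\big)\big|\le-\log|f_\alpha(k)|.
\]
The function $f_\alpha$ is real analytic on the connected group $K$, and $f_\alpha(1)=1$. It is therefore non-zero almost everywhere. Hence there is $\eta>0$, independent of $U$ and $H$, such that $\min_{\alpha\in\Delta}|f_\alpha(k)|\ge\eta$ with probability at least $3/4$. The $\chi_\alpha$ form a basis of $\af^*$, and the lemma follows. \qed

\end{document}
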